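\documentclass[a4paper]{amsart}
\allowdisplaybreaks
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,esint,enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\renewcommand{\phi}{\varphi}
\newcommand{\gradh}{{}^h\nabla}
\newcommand{\Sc}{\mathrm{R}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
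\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Sharp thresholds for distributional scalar curvature]{Sharp thresholds for distributional scalar curvature bounds, and Ricci--DeTurck flow of almost continuous metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider metrics $g_0$ on $M^n$ which are uniformly equivalent to a smooth metric $h$ and have distributional scalar curvature at least $b$. If $h$ is complete, its curvature and all derivatives thereof are bounded, $g_0\in W^{1,2+\si}_{\loc}$ with $\si\in(0,1]$, and $|g_0-h|\le c(n)\si$, we show that the Ricci--DeTurck flow preserves the lower bound. For $n\geq3$ the linear dependence on $\si$ is optimal, and the statement is false for continuous $W^{1,2}$-metrics. Without closeness to $h$, the critical exponent is $3-\frac2n$. For $2\le p<3-\frac2n$ every closed manifold has an $L^\infty\cap W^{1,p}$-metric of positive distributional scalar curvature. For $p\geq3-\frac2n$ every $L^\infty\cap W^{1,p}$-metric of non-negative distributional scalar curvature on a torus is flat.
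\end{abstract}

\maketitle

\section{Introduction}

In this paper we ask how much regularity is needed for a lower bound on the distributional scalar curvature of Lee--LeFloch~\cite{LL} to have the consequences known in the smooth case. Throughout, $(M^n,h)$ is a smooth connected Riemannian manifold and $g_0$ is an \emph{$L^\infty$-metric}, that is, $\Lambda^{-1}h\le g_0\le\Lambda h$ for some $\Lambda<\infty$. We say that $g_0$ is \emph{$\ep$-close to $h$} if
\[
(1-\ep)h\le g_0\le(1+\ep)h .
\]
For small $\ep$ such metrics are called almost continuous, and Simon~\cite{Simon} showed that they can be smoothed by the Ricci--DeTurck flow.

Jiang--Sheng--Zhang~\cite{JSZ} proved that the flow preserves distributional lower bounds on closed manifolds if $g_0\in W^{1,p}$, $p>n$. Litzinger--Simon~\cite[Theorem~1.3]{LS} proved this on closed manifolds for $g_0\in W^{1,2+\si}$, provided $g_0$ is $\ep(\si,n)$-close to $h$. The constant in their proof is at most of order $\si^3$. Later, Lee--Litzinger--Simon~\cite{LLS} treated $L^\infty\cap W^{1,n}$-metrics on manifolds of bounded geometry, and proved torus rigidity in that class.

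Our first result extends the theorem of Litzinger--Simon to complete manifolds and to a constant which is linear in $\si$. Only local Sobolev regularity is assumed, and no injectivity radius bound is needed.

\begin{thm}\label{main1}
For any $n\geq2$ there exists $c(n)>0$ with the following property. Let $(M^n,h)$ be complete with $K_j:=\sup_M|\gradh^j\Rm(h)|<\infty$ for all $j\in\N_0$. Let $\si\in(0,1]$, and let $g_0\in W^{1,2+\si}_{\loc}(M)$ be $c(n)\si$-close to $h$, with $\Sc_{g_0}\geq b$ in the distributional sense for some $b\in\R$.

Then the $h$-Ricci--DeTurck flow $g(t)_{t\in(0,T]}$ starting from $g_0$ (see Section~\ref{prelim}) satisfies $\Sc_{g(t)}\geq b$ for all $t\in(0,T]$.
\end{thm}

Two problems are left open in the introduction of \cite{LS}. The first is the case $\si=0$, even for continuous $g_0$. The second is whether, in dimensions $n<8$, an $L^\infty\cap W^{1,p}$-metric with $2<p<\frac52$ and $\Sc_{g_0}\geq0$ guarantees the existence of a smooth metric of non-negative scalar curvature. In dimensions $n\geq8$ this fails, by the examples of Cecchini--Frenck--Zeidler~\cite{CFZ}. Our second result gives examples on every closed manifold of dimension at least three.

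\begin{thm}\label{main2}
For any $n\geq3$ there exist $C(n),\si_0(n)>0$ with the following property. Let $(M^n,h)$ be closed and $b\in\R$. Then there is an $L^\infty$-metric $g_0\in W^{1,2}(M)$, smooth outside a Cantor set, with $\Sc_{g_0}\geq b$ in the distributional sense. It can be chosen to satisfy any one of the following conditions.
\begin{enumerate}[label=(\roman*)]
\item For given $\ep>0$, the metric $g_0$ is continuous and $\ep$-close to $h$.
\item For given $\si\in(0,\si_0(n)]$, the metric $g_0$ is in $W^{1,2+\si}(M)$ and is $C(n)\si$-close to $h$.
\item For given $\si\in(0,1-\frac2n)$, the metric $g_0$ is in $W^{1,2+\si}(M)$.
\end{enumerate}
\end{thm}

The manifold $\T^n\#\T^n$ has no smooth metric of non-negative scalar curvature \cite{GL}. So (i) answers the first problem negatively, and (ii) shows that Theorem~\ref{main1} is optimal for small $\si$, up to the value of $c(n)$. The positive mass theorem also fails in each of the three classes: see Theorem~\ref{model}.

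The last result shows that the range in (iii) is exact, including the endpoint. Following Gromov--Lawson~\cite{GL}, a closed manifold is \emph{compactly enlargeable} if, for every $\ep>0$, some finite spin cover has a smooth $\ep$-Lipschitz map of non-zero degree to the unit sphere $S^n$. Tori are examples.

\begin{thm}\label{main3}
Let $M^n$, $n\geq3$, be closed and compactly enlargeable. Let $g_0\in W^{1,3-\frac2n}(M)$ be an $L^\infty$-metric with $\Sc_{g_0}\geq b$ in the distributional sense, where $b\geq0$.

Then $b=0$. If $M=\T^n$ or $n=3$, then there are a smooth flat metric $g_\infty$ on $M$ and a bi-Lipschitz homeomorphism $F:M\to M$ with $g_0=F^*g_\infty$ almost everywhere.
\end{thm}

This lowers the exponent $n$ in the torus rigidity theorem of \cite{LLS} to its optimal value. A closed oriented three-manifold without a metric of positive scalar curvature is compactly enlargeable, see Kotschick--Neofytidis~\cite[Theorem~3]{KN}. The second problem is therefore also settled for closed oriented manifolds. The answer is negative in the whole range $2<p<\frac52$ if $n\geq4$, and for $n=3$ it is positive exactly when $p\geq\frac73$.

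The number $3-\frac2n$ has appeared before, as a codimension. Bi--Zhu~\cite[Theorem~D]{BZ} rule out positive scalar curvature on enlargeable spaces which are smooth outside a closed set of Assouad codimension greater than $3-\frac2n$, and suggest that this is the natural threshold. See Khuri--Wang--Wang~\cite{KWW} and Wang--Wang--Xie~\cite{WWX} for related results. Our examples show that this codimension cannot be lowered, even for $L^\infty$-metrics (Remark~\ref{assouad}). In Theorem~\ref{main3}, on the other hand, $g_0$ need not be smooth anywhere.

We do not determine the best constant $c(n)$. We also do not know whether, for $4\le n\le7$ and $3-\frac2n\le p<n$, every closed manifold with an $L^\infty\cap W^{1,p}$-metric satisfying $\Sc_{g_0}\geq0$ has a smooth metric with the same bound.

\section{Ricci--DeTurck flow and distributional scalar curvature}\label{prelim}

In this section and the next, norms and balls refer to $h$. The $h$-Ricci--DeTurck flow is the equation $\partial_tg=-2\Ric(g)+\mathcal L_Wg$, where $W^k=g^{ij}(\Gamma(g)^k_{ij}-\Gamma(h)^k_{ij})$. With $\Box:=\partial_t-g^{ij}\,\gradh_i\gradh_j$ it takes the form
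\begin{equation}\label{RDT}
\Box g=g^{-1}*g*\Rm(h)+g^{-1}*g^{-1}*\gradh g*\gradh g .
\end{equation}
On functions we have $\Box=\partial_t-\Delta_g-W$, and hence
\begin{equation}\label{scalev}
\Box\,\Sc_g=2|\Ric(g)|_g^2\geq0 .
\end{equation}

\begin{thm}[{Simon~\cite[Lemma~5.1, Theorem~5.2]{Simon}, see \cite[Theorem~3.4]{LS}}]\label{existence}
Let $(M,h)$ be as in Theorem~\ref{main1}, and let $g_0$ be smooth and $\ep$-close to $h$, where $0<\ep\le\ep_0(n)$. Then there are $T=T(n,\ep,K_0)\in(0,1]$ and a smooth solution $g(t)_{t\in[0,T]}$ of \eqref{RDT} with $g(0)=g_0$, which is $2\ep$-close to $h$ and satisfies $|\gradh^jg(t)|^2\le c_j(n,h)t^{-j}$ for all $j\in\N$.
\end{thm}

For non-smooth $g_0$ which is $\ep$-close to $h$, $2\ep\le\ep_0(n)$, the flow is constructed by mollification, as in \cite{Simon,LS}. Take a locally finite partition of unity $(\eta_\al)$ with compact supports in charts. Let $g_\al^\de$ be the mollification of $g_0$ at scale $c_\al\de$ in the chart $\al$, and put $g^\de:=\sum_\al\eta_\al g^\de_\al$. For suitable $c_\al>0$, the metrics $g^\de$, $\de\in(0,1]$, are $2\ep$-close to $h$. Their flows subconverge smoothly on compact subsets of $M\times(0,T]$ as $\de\searrow0$. By the \emph{flow starting from $g_0$} we mean any such limit.

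For smooth $g$ one has $\Sc_g=-\dv_hZ(g)+L(g)$, where $Z(g)$ is linear in $\gradh g$ and $L(g)-g^{ij}\Ric(h)_{ij}$ is quadratic in $\gradh g$, with coefficients depending smoothly on $g$. For an $L^\infty$-metric $g\in W^{1,2}_{\loc}$ and compactly supported $\phi\in L^\infty\cap W^{1,2}$ we may thus put
\[
\langle\Sc_g-b,\phi\rangle:=\int_M\big(h(Z(g),\gradh\phi)+(L(g)-b)\phi\big)\,dh .
\]

\begin{defi}[Lee--LeFloch~\cite{LL}]
We say that $\Sc_g\geq b$ \emph{in the distributional sense} if $\langle\Sc_g-b,\phi\frac{dg}{dh}\rangle\geq0$ for all non-negative $\phi\in C_c^\infty(M)$.
\end{defi}

Both $\frac{dg}{dh}$ and its reciprocal lie in $L^\infty\cap W^{1,2}_{\loc}$. By approximation, it is therefore equivalent to require $\langle\Sc_g-b,\phi\rangle\geq0$ for all non-negative, compactly supported $\phi\in L^\infty\cap W^{1,2}$.

The following lemma is an application of Friedrichs' commutator argument; compare Hafemann~\cite{Haf}.

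\begin{lem}\label{mollify}
Let $2\le p<\infty$, and let $g_0\in W^{1,p}_{\loc}$ be as above, with $\Sc_{g_0}\geq b$ in the distributional sense. Then $(b-\Sc_{g^\de})_+\to0$ in $L^{p/2}_{\loc}$ as $\de\searrow0$.
\end{lem}

\begin{proof}
In coordinates $\Sc_g=\partial(A(g)\partial g)+B(g)(\partial g,\partial g)$ with smooth $A,B$. Locally,
\[
\|g_\al^\de-g_0\|_{L^p}=O(\de),\qquad\|\partial g_\al^\de-\partial g_0\|_{L^p}=o(1),\qquad\|\partial^2g^\de_\al\|_{L^p}=o(\de^{-1}).
\]
Since $\sum\eta_\al=1$, we also have $\partial^2g^\de-\sum\eta_\al\partial^2g_\al^\de\to0$ in $L^p_{\loc}$. By H\"older's inequality,
\[
\Sc_{g^\de}-\sum_\al\eta_\al\Sc_{g_\al^\de}\to0,\qquad\partial\big((A(g_\al^\de)-A(g_0))\partial g_\al^\de\big)\to0\qquad\text{in }L^{p/2}_{\loc}.
\]
Let $\rho$ be the mollifier at scale $c_\al\de$. For $a\in W^{1,p}$ and $v\in L^p$ the function
\[
\partial\big(a(v*\rho)-(av)*\rho\big)(x)=\partial a(x)\,(v*\rho)(x)+\int(a(x)-a(y))v(y)\,\partial\rho(x-y)\,dy
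\]
has $L^{p/2}$-norm at most $C\|\partial a\|_{L^p}\|v\|_{L^p}$. It tends to zero for smooth $a,v$, and hence for all $a,v$. Taking $a=A(g_0)$ and $v=\partial g_0$, we get $\Sc_{g_\al^\de}-\Sc_{g_0}*\rho\to0$ in $L^{p/2}_{\loc}$. As $\Sc_{g_0}*\rho\geq b$, the claim follows.
\end{proof}

\section{Preservation of lower bounds for almost continuous \texorpdfstring{$W^{1,2+\si}_{\loc}$}{Sobolev}-metrics}

Rather than testing with the conjugate heat equation, we estimate $(b-\Sc_{g(t)})_+$ directly in $L^q$. We use a weight of the form $1+\Lambda|g-h|^2$, as in Deruelle--Schulze--Simon~\cite{DSS} and \cite[Section~4]{LS}. The localisation over dyadic time intervals is similar to arguments of Bamler~\cite{Bam} and Burkhardt-Guim~\cite{BG}.

\begin{thm}\label{Lq}
For any $n\geq2$ there exists $c(n)>0$ with the following property. Let $q\in(1,\frac32]$ and $b\in\R$, and let $g(t)_{t\in[0,T]}$ be a solution as in Theorem~\ref{existence} with $\ep\le c(n)(q-1)$. Then $u:=(b-\Sc_g)_+$ satisfies
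\[
\int_{B_h(x_0,r)}u^q(t)\,dh\le C\int_{B_h(x_0,r+7\ell)}u^q(0)\,dh+Ce^{Cr-\ell^2/C}
\]
for all $x_0\in M$, $r>0$, $\ell\geq1$ and $t\in(0,T]$, where $C=C(n,h,q,b)$.
\end{thm}

\begin{proof}
For small $\ep$, equation \eqref{RDT} gives $\Box|g-h|^2\le-|\gradh g|^2+C(n)\ep K_0$. Hence $\Theta:=1+\ep^{-1}|g-h|^2$ satisfies
\[
1\le\Theta\le2,\qquad|\gradh\Theta|\le C(n)|\gradh g|,\qquad\Box\Theta\le-\ep^{-1}|\gradh g|^2+C(n)K_0 .
\]
For $\al>0$ let $v:=\frac12\big(b-\Sc_g+\sqrt{(b-\Sc_g)^2+\al^2}\big)>0$. Then $\Box v\le0$, by \eqref{scalev} and convexity. So $z:=v^q$ satisfies $\Box z\le-\frac{q-1}2z^{-1}|\gradh z|^2$.

Fix $s\in(0,T]$, put $d:=\dist_h(\cdot,B_h(x_0,r))$, and for $t\in[\frac s2,s]$ let
\[
\xi:=\frac{(q-1)d^2}{4c_1(2s-t)},\qquad\text{so that}\qquad\frac{c_1}{q-1}|\gradh\xi|^2\le\partial_t\xi .
\]
Here $c_1=c_1(n)$ is the constant appearing in the next inequality. On $[\frac s2,s]$ all derivatives of $g$ are bounded, and volumes grow at most exponentially. We may thus write $\partial_t(z\Theta)=\Box(z\Theta)+g^{ij}\,\gradh_i\gradh_j(z\Theta)$ and integrate by parts:
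\begin{align*}
\frac{d}{dt}\int_Mz\Theta e^{-\xi}dh
&\le\int_M\Big(-\frac{q-1}2\frac{|\gradh z|^2}z-\frac1\ep z|\gradh g|^2+C(n)K_0z-z\,\partial_t\xi\\
&\qquad\qquad+C(n)\big(|\gradh g|+|\gradh\xi|\big)\big(|\gradh z|+z|\gradh g|\big)\Big)e^{-\xi}dh\\
&\le\int_M\Big(\Big(\frac{c_1}{q-1}-\frac1\ep\Big)|\gradh g|^2+\frac{c_1}{q-1}|\gradh\xi|^2-\partial_t\xi+c_2\Big)ze^{-\xi}dh,
\end{align*}
where $c_2=C(n)K_0$. If $\ep\le(q-1)/c_1$, then $e^{-c_2t}\int_Mz\Theta e^{-\xi}dh$ is non-increasing.

Now let $\al\searrow0$, and put $I(r,t):=e^{-c_2t}\int_{B_h(x_0,r)}u^q\Theta\,dh$. Since $u\le C/t$, there is $\mu=\mu(n,q)>0$ such that, for every $\ell>0$,
\[
I(r,s)-I(r+\ell,\tfrac s2)\le Cs^{-q}\int_{\{d\geq\ell\}}e^{-2\mu d^2/s}dh\le Cs^{-q}e^{Cr}e^{-\mu\ell^2/s}.
\]
We iterate this with the times $2^{-k}t$ and the increments $2^{-k/4}\ell$, $k\in\N_0$, whose sum is less than $7\ell$. As $g$ is smooth up to $t=0$, we obtain
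\[
I(r,t)\le I(r+7\ell,0)+Ce^{C(r+7\ell)}\sum_{k\geq0}(2^k/t)^qe^{-\mu\ell^22^{k/2}/t}.
\]
For $\ell\geq1\geq t$ the sum is at most $Ce^{-\mu\ell^2/2}$, which proves the estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Apply Theorem~\ref{Lq} with $q=1+\frac\si2$ to the flows starting from $g^\de$, and let $\de\searrow0$. By Lemma~\ref{mollify},
\[
\int_{B_h(x_0,r)}(b-\Sc_{g(t)})_+^q\,dh\le Ce^{Cr-\ell^2/C}.
\]
Letting $\ell\to\infty$ gives $\Sc_{g(t)}\geq b$.
\end{proof}

\begin{rem}
On closed surfaces, $W^{1,2}$-regularity of an almost continuous metric is enough. Along the two-dimensional Ricci flow,
$\frac d{dt}\int u\,dg\le-\int_{\{u>0\}}\Sc_g(\Sc_g+u)\,dg\le|b|\int u\,dg$.
The integral $\int u\,dg$ is invariant under diffeomorphisms, so Lemma~\ref{mollify} with $p=2$ gives the claim.
\end{rem}

\section{Metrics with positive distributional scalar curvature on arbitrary closed manifolds}

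We first construct scalar-flat metrics of negative mass on $\R^n$, $n\geq3$. We multiply the Euclidean metric $g_E$ by $u^{4/(n-2)}$, where $u$ is harmonic outside a Cantor set and vanishes on it. Vanishing conformal factors are familiar from the zero area singularities of Bray--Jauregui~\cite{BJ}. The point here is that, for a Cantor set, the degeneracy can be removed by a change of coordinates.

\begin{thm}\label{model}
Let $n\geq3$. In each of the cases (i)--(iii) of Theorem~\ref{main2} there are a Cantor set $S\subset B(0,1)$ and an $L^\infty$-metric $g_*\in W^{1,2}_{\loc}(\R^n)$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Outside $S$, the metric $g_*$ is smooth and scalar-flat, and $|\partial g_*|\le C\dist(\cdot,S)^{-1}$. It is asymptotically flat with negative mass.
\item The set $S$ has zero $W^{1,2}$-capacity, and $\Sc_{g_*}=0$ as a distribution.
\item In case (i), $g_*$ is continuous and $\ep$-close to $g_E$. In case (ii), it is $C(n)\si$-close to $g_E$. In cases (ii) and (iii), $\dist(\cdot,S)^{-1}\in L^{2+\si}_{\loc}$.
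\end{enumerate}
\end{thm}

\begin{proof}
Let $\tau>0$ be small. In this proof the positive constants $c,c_1,c_2,\dots$, and those implicit in $\asymp$, depend only on $n$. The constants $C,C_1$ may also depend on $\tau$.

\emph{Step 1: the Cantor set.} Let $\{z_1,\dots,z_N\}$ be a maximal $8\tau$-separated subset of the sphere $\partial B(0,\frac18)$. Then
\begin{equation}\label{net}
N\asymp\tau^{1-n},\qquad\frac1N\sum_{l\neq i}|z_i-z_l|^{2-n}\asymp1\quad\text{for each }i.
\end{equation}
We use radii $r_k$ with $r_0=1$ and $\tau^3\le r_{k+1}/r_k\le\tau$, for which $\sum N^{-k}r_k^{2-n}$ converges, and we put
\[
\ga_k:=\frac{N^{-k}r_k^{2-n}}{\sum_{j\geq k}N^{-j}r_j^{2-n}} .
\]
In case (iii) we take $r_k=\tau^k$, so that $\ga_k\geq\frac12$. In case (i) we prescribe $\ga_k=\ga/(k+1)$, and in case (ii) $\ga_k=\ga$, with a small $\ga\in(0,\frac12]$. These values are realised by
\[
N^{-k}r_k^{2-n}:=\frac{\ga_k}{\ga}\prod_{j<k}(1-\ga_j),
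\]
since the series then telescopes. In these two cases $1\le N(r_{k+1}/r_k)^{n-2}\le4$, so the ratios lie in $[\tau^3,\tau]$ for small $\tau$. In all three cases $\sum\ga_k=\infty$.

For words $I$ in the letters $1,\dots,N$, of length $|I|=k$, define $x_\emptyset:=0$, $x_{Ii}:=x_I+r_kz_i$, and
\[
B_I:=B(x_I,r_k),\quad P_I:=\overline{B_I}\setminus\bigcup_iB_{Ii},\quad K:=\bigcap_k\bigcup_{|I|=k}\overline{B_I},\quad K_I:=K\cap B_I .
\]
The balls $2B_{Ii}$ are disjoint and lie in $\frac14B_I$. In particular $K\cap2B_I=K_I\subset\frac14B_I$. From now on $k=|I|$, and $I^-$ is $I$ without its last letter. Let $\nu_I$ be the probability measure on $K_I$ which gives equal mass to all pieces of the same generation. By \eqref{net},
\begin{equation}\label{potential}
\int|x-y|^{2-n}d\nu_I(y)\asymp\sum_{j\geq k}N^{k-j}r_j^{2-n}=\frac{r_k^{2-n}}{\ga_k}\qquad\text{for all }x\in K_I .
\end{equation}

\emph{Step 2: the conformal factor.} By \eqref{potential}, $K$ has positive capacity. Let $\omega$ be its equilibrium measure, and put
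\[
u(x):=1-\int|x-y|^{2-n}d\omega(y).
\]
By classical potential theory \cite{Lan}, $u$ is subharmonic, $0\le u<1$, and $u$ is positive and harmonic outside $K$. It vanishes on $K$ outside a polar set, and hence $\nu_I$-almost everywhere.

Let $a_I:=\max_{\partial B_I}u=\sup_{B_I}u$, and $a_{\emptyset^-}:=1$. In $B_I$ we write $u=H_I-G_I\omega$, where $H_I$ is the harmonic extension of $u|_{\partial B_I}$ and $G_I$ is the Green operator of $B_I$. Harnack's inequality in $2B_I\setminus\frac14\overline{B_I}$ gives $H_I\asymp a_I$. The kernel of $G_I$ is $\asymp|x-y|^{2-n}$ for $x,y\in\frac14B_I$. Integrating $u=H_I-G_I\omega$ against $\nu_I$ and using \eqref{potential}, we get
\begin{equation}\label{mass}
\omega(K_I)\asymp\ga_ka_Ir_k^{n-2}.
\end{equation}
It follows that
\begin{equation}\label{decay}
u\le(1-c\ga_k)a_I\ \text{ on }\tfrac14B_I,\qquad\text{and hence}\qquad a_I\le\prod_{j<k}(1-c\ga_j).
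\end{equation}
Thus $u$ is continuous and vanishes on $K$.

Harnack's inequality also gives $C^{-1}a_{I^-}\le u\le a_I$ on $P_I$. (For $I=\emptyset$, note that $u\geq1-(4|x|)^{2-n}$.) We claim that
\begin{equation}\label{slow}
|u-a_I|+r_k|\partial u|+(a_{I^-}-a_I)\le C\ga_ka_I\qquad\text{on }P_I .
\end{equation}
In case (iii) this is clear, because $\ga_k\geq\frac12$. In cases (i) and (ii) put $o_I:=a_I^{-1}\osc_{\partial B_I}u$. The gradient estimate for $H_I$ and \eqref{mass} give
\[
\osc_{B_{Ii}}H_I\le c_1\tau o_Ia_I,\qquad0\le G_I\omega\le C_1\ga_ka_I\ \text{ on }P_I .
\]
We now fix $\tau=\tau(n)$ with $c_1\tau\le\frac18$. By \eqref{mass}, $1-u\le C\ga_0$ outside $B_\emptyset$. So there is $A=A(n)\geq8C_1$ with $o_\emptyset\le A\ga_0$. We require $(A+C_1)\ga\le\frac12$. If $o_I\le A\ga_k$, then
\[
\big(1-(A+C_1)\ga_k\big)a_I\le u\le a_I\quad\text{on }P_I .
\]
In particular $a_{Ii}\geq\frac12a_I$. Since $\ga_k\le2\ga_{k+1}$, we get $o_{Ii}\le2(\frac A8+C_1)\ga_k\le A\ga_{k+1}$. By induction the last display holds for all $I$. Applying it to $I^-$, $I$ and the words $Ii$, and using the interior gradient estimate, we obtain \eqref{slow}.

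\emph{Step 3: the change of coordinates.} Let $\la_I:=a_I^{2/(n-2)}\le\la_{I^-}$ and $\rho_I:=\la_Ir_k$. Put $y_\emptyset:=0$ and $y_{Ii}:=y_I+\la_I(x_{Ii}-x_I)$. Fix a smooth non-decreasing function $\zeta$ with $\zeta=0$ on $[0,\frac12]$ and $\zeta=1$ on $[\frac34,\infty)$. Define $F$ to be the identity outside $B_\emptyset$, and
\[
F(x):=y_I+\Big(\la_I+(\la_{I^-}-\la_I)\,\zeta\big(|x-x_I|/r_k\big)\Big)(x-x_I)\qquad\text{for }x\in P_I .
\]
The formulas for $I$ and $Ii$ agree near $\partial B_{Ii}$. The formula for $I$ defines a diffeomorphism from $B_I$ onto $B_I':=B(y_I,\la_{I^-}r_k)$, which maps $B_{Ii}$ onto $B_{Ii}'$. Hence $F$ is a diffeomorphism from $\R^n\setminus K$ onto $\R^n\setminus S$, where $S:=\bigcap_k\bigcup_{|I|=k}\overline{B_I'}$ is a Cantor set. We define
\[
g_*:=F_*\big(u^{\frac4{n-2}}g_E\big)\ \text{ on }\R^n\setminus S,\qquad g_*:=g_E\ \text{ on }S .
\]
This metric is scalar-flat outside $S$, and its mass is $-2\omega(K)<0$.

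On $P_I$ the matrix $dF$ is symmetric. By \eqref{slow} its eigenvalues lie between $\la_I$ and $(1+C\ga_k)\la_I$, and $|\partial^2F|\le C\ga_k\la_I/r_k$. Consequently $C^{-1}g_E\le g_*\le Cg_E$, and
\begin{equation}\label{gstar}
|g_*-g_E|+\rho_I|\partial g_*|\le C\ga_k,\qquad C^{-1}\rho_I\le\dist(\cdot,S)\le C\rho_I\qquad\text{on }F(P_I).
\end{equation}
This proves (a).

\emph{Step 4: integrability.} By \eqref{mass} and \eqref{decay},
\begin{equation}\label{sum}
\ga_k\sum_{|I|=k}\rho_I^{n-2}\asymp\sum_{|I|=k}a_I\,\omega(K_I)\le\omega(K)\prod_{j<k}(1-c\ga_j).
\end{equation}
With \eqref{gstar} this gives
\[
\int_{B(0,1)\setminus S}|\partial g_*|^2dx\le C\sum_k\ga_k\prod_{j<k}(1-c\ga_j)<\infty,
\]
since the last series telescopes.

The Lipschitz functions $\chi_j:=\min\{1,\frac1j(\frac1u-1)\}\circ F^{-1}$ equal $1$ near $S$, decay at infinity, and tend to zero outside $S$. The flux of $u$ through its regular level sets is a constant $\Xi$. By the coarea formula,
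\[
\int|\nabla\chi_j|^2_{g_*}dg_*=\frac1{j^2}\int_{\{u>1/(j+1)\}}\frac{|\partial u|^2}{u^2}\,dx=\frac{\Xi}j\to0 .
\]
So $S$ has zero capacity and zero measure. Multiplying by $1-\chi_j$ shows that $g_*\in W^{1,2}_{\loc}$. Testing with $(1-\chi_j)\phi$ shows that, for any $L^\infty\cap W^{1,2}_{\loc}$-metric which is smooth outside $S$, a scalar curvature bound outside $S$ holds in the distributional sense everywhere. This proves (b).

In case (i), (c) follows from \eqref{gstar} for small $\ga$, because $\ga_k\to0$. In the other cases it remains to show that $\sum_I\rho_I^{n-2-\si}<\infty$. In case (ii) we have $\rho_I\geq C^{-k-1}$ with $C=C(n)$. By \eqref{sum} the series converges if $C^\si(1-c\ga)<1$. This holds when $\ga$ is a suitable dimensional multiple of $\si$, a choice which is permitted for $\si\le\si_0(n)$.

In case (iii) we claim that
\begin{equation}\label{linear}
a_{Ii}\le c_2\tau a_I .
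\end{equation}
Normalise so that $B_I=B(0,1)$ and $a_I=1$, and let $m:=\max_{|x|=1/8}u$. By the maximum principle, $u\le m+c_3(|x|-\frac18)_+$ in $B_I$. With $m':=m+16c_3\tau$, the function $m'-u$ is thus non-negative and superharmonic on $B(z_i,16\tau)$, and $a_{Ii}\le m'$. By \eqref{decay} for the word $Ii$, we have $m'-u\geq\frac c2m'$ on $B(z_i,\frac\tau4)$. Comparison with a radial harmonic function gives $m'-u\geq c_4m'$ on $B(z_i,8\tau)$. These balls cover $\partial B(0,\frac18)$, so $c_4m'\le m'-m=16c_3\tau$. This proves \eqref{linear}.

By \eqref{linear}, $\rho_{Ii}\le c_5\tau^{n/(n-2)}\rho_I$. Together with \eqref{net} this yields
\begin{equation}\label{contract}
\sum_{i=1}^N\rho_{Ii}^{n-2-\si}\le c_6\,\tau^{1-\frac{n\si}{n-2}}\rho_I^{n-2-\si}\le\frac12\rho_I^{n-2-\si},
\end{equation}
provided $\si<1-\frac2n$ and $\tau=\tau(n,\si)$ is small. So the series converges.
\end{proof}

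We now place many small copies of $g_*$ in $M$. The first step is a cut-off argument of Lohkamp~\cite{Loh}.

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $\eta>0$ be so small that $u<1-2\eta$ on $\overline{B(0,1)}$. Take a smooth concave function $\psi$ with $\psi(t)=t/(1-\frac32\eta)$ for $t\le1-2\eta$, and $\psi(t)=1$ for $t\geq1-\eta$. Put $\hat g:=F_*(\psi(u)^{4/(n-2)}g_E)$. This metric is a constant multiple of $g_*$ on $B(0,1)$, satisfies $|\hat g-g_*|\le C\eta$, and equals $g_E$ outside some ball $B(0,R)$. Outside $K$ the function $\psi(u)$ is superharmonic and not harmonic. So $\Sc_{\hat g}\geq0$ outside $S$, and $\Sc_{\hat g}>0$ on some closed ball disjoint from $S$.

For small $s>0$ let $\{p_j\}$ be a maximal $s$-separated set in $(M,h)$, with Voronoi cells $V_j$. In normal coordinates at $p_j$, interpolate between $h$ outside $B(0,\frac s2)$ and $g_E$ on $B(0,\frac s4)$. Since $h-g_E$ vanishes to second order at the origin, the scalar curvature remains bounded by some $C_0$ independent of $s$. On $B(0,\frac s4)$ replace $g_E$ by the metric with coefficients $\hat g_{il}(4Rx/s)$. The resulting metric $g_s$ is smooth outside a Cantor set $S_s$, and there $\Sc_{g_s}\geq-C_0$. Moreover $\Sc_{g_s}\geq cs^{-2}$ on balls $D_j\subset V_j$ of volume at least $cs^n$. Here and in the next paragraph, constants are independent of $s$.

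Choose a smooth function $f$ with $f=C_0+|b|+1$ outside $\bigcup D_j$, with $|f|\le C$, and with $\int_{V_j}f\,dg_s=0$ for all $j$. Let $v\in W^{1,2}(M)$ be the solution with mean zero of
\[
-\tfrac{4(n-1)}{n-2}\Delta_{g_s}v=f .
\]
The metrics $g_s$ are uniformly equivalent to $h$. So the De Giorgi--Nash--Moser estimates give $\|v\|_{C^\al}\le C$ for some $\al>0$. As $f$ has mean zero on each cell,
\[
\int_M|\nabla v|^2dg_s\le\int_Mfv\,dg_s\le Cs^\al .
\]
Hence $v\to0$ uniformly as $s\searrow0$. For small $s$, the metric $g_0:=(1+v)^{4/(n-2)}g_s$ therefore satisfies
\[
\Sc_{g_0}=(1+v)^{-\frac{n+2}{n-2}}\big(f+(1+v)\Sc_{g_s}\big)\geq b\qquad\text{on }M\setminus S_s .
\]
Since $g_0\in W^{1,2}$ and $S_s$ has zero capacity, this holds on $M$ in the distributional sense.

In case (i), $g_0$ is continuous. For fixed $s$, Theorem~\ref{model}(a) and the interior gradient estimate give $|\gradh g_s|+|\gradh v|\le C\dist(\cdot,S_s)^{-1}$. So $g_0\in W^{1,2+\si}$ in cases (ii) and (iii). Closeness to $h$ in cases (i) and (ii) follows by choosing $\eta$, and then $s$, small.
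\end{proof}

\begin{rem}\label{assouad}
In case (iii), the set $S\cap B_I'$ has distance at least $C^{-1}\rho_I$ from the rest of $S$, and $\rho_{Ii}\geq C^{-1}\rho_I$. By \eqref{contract} it can be covered by $C(\rho_I/r)^{n-2-\si}$ balls of any radius $r<\rho_I$. So the singular set has Assouad codimension at least $2+\si$, which can be arbitrarily close to $3-\frac2n$.
\end{rem}

\section{Obstructions and rigidity for \texorpdfstring{$W^{1,3-\frac2n}$}{critical Sobolev}-metrics}

In this section $M$ is closed, $n\geq3$, and $\si:=1-\frac2n$. To reach the endpoint exponent we need smooth approximations whose curvature error has a single size $\la^2$. We obtain them by Lipschitz truncation, a technique which goes back to Acerbi--Fusco~\cite{AF}.

\begin{lem}\label{truncate}
Let $2<p<\infty$, and let $g\in W^{1,p}(M)$ be an $L^\infty$-metric with $\Sc_g\geq b$ in the distributional sense. Then there are numbers $\la_j\to\infty$, smooth metrics $g_j\to g$ in $W^{1,p}$ which are uniformly equivalent to $h$, and measurable functions $0<e_j\le C$ with $\la_j^p\int_Me_j\,dh\to0$, such that
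\begin{equation}\label{almost}
\int_M(\Sc_{g_j}-b)\phi\,dg_j\geq-\int_Me_j\big(\la_j|\nabla\phi|_{g_j}+\la_j^2\phi\big)\,dg_j
\end{equation}
for all non-negative $\phi\in W^{1,1}(M)$.
\end{lem}

\begin{proof}
For large $\la$, let $\Omega$ be the open set on which the uncentred maximal function of $1+|\gradh g|^2$ exceeds $\la^2$. This maximal function is in $L^{p/2}$, so $\la^p\vol(\Omega)\to0$ as $\la\to\infty$. Take a Whitney cover of $\Omega$ by balls $B_i$, with partition of unity $(\eta_i)$. Let $B_i^*\subset\Omega$ be enlargements by a fixed factor which have bounded overlap and contain all $B_l$ meeting $B_i$. A fixed dilate of $B_i$ meets $M\setminus\Omega$, so
\begin{equation}\label{avg}
\fint_{B_i^*}(1+|\gradh g|^2)\,dh\le C\la^2 .
\end{equation}
For $f\in W^{1,2}$ put $\mathcal Tf:=f-\sum_i\eta_i(f-\fint_{B_i}f)$. By the Poincar\'e inequality the sum converges in $W^{1,2}$. The operator $\mathcal T$ preserves constants and order, it leaves $f$ and $\gradh f$ unchanged almost everywhere outside $\Omega$, and
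\begin{equation}\label{whitney}
|\mathcal Tf|\le C\fint_{B_i^*}|f|,\qquad|\gradh\mathcal Tf|\le C\fint_{B_i^*}|\gradh f|\qquad\text{on }B_i .
\end{equation}

Embed $(TM,h)$ isometrically in a trivial bundle, extend $g$ by the identity on the orthogonal complement, apply $\mathcal T$ to the matrix entries, and restrict to $TM$. The resulting metric $g_\la$ is uniformly equivalent to $h$, agrees with $g$ outside $\Omega$, and satisfies $|\gradh g_\la|\le C\la$. In particular $g_\la\to g$ in $W^{1,p}$. For smooth $\phi\geq0$ we have
\[
\langle\Sc_{g_\la}-b,\phi\rangle\geq\langle\Sc_{g_\la}-b,\phi\rangle-\langle\Sc_g-b,\mathcal T\phi\rangle\geq-C\int_\Omega\big(\la|\gradh\phi|+\la^2\phi\big)\,dh .
\]
Indeed, the integrands cancel outside $\Omega$, and on each $B_i$ we use \eqref{avg} and \eqref{whitney}.

Let $g'$ be a mollification of $g_\la$, so that $|\gradh g'|\le C\la$. The inequality persists for $g'$ if the characteristic function $1_\Omega$ is replaced by the bounded function
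\[
e:=1_\Omega+\la^{-1}|Z(g')-Z(g_\la)|+\la^{-2}|L(g')-L(g_\la)|+\la^{-p-1}.
\]
If the mollification is fine enough, then $\la^p\int e\,dh\to0$ and $g'\to g$ in $W^{1,p}$. Replacing $\phi$ by $\phi\frac{dg'}{dh}$ and $e$ by $Ce$ gives \eqref{almost} for smooth $\phi$. The general case follows by density.
\end{proof}

We use Dirac operators with a potential and the twistor form of the Lichnerowicz formula, as in Cecchini--Zeidler~\cite{CZ}. Wang--Wang--Xie~\cite{WWX} combine such operators with weights in order to treat singular sets. In odd dimensions we use spectral flow, compare Li--Su--Wang~\cite{LSW}.

Assume that $M$ is spin. Let $\Sigma$ be a point if $n$ is even and a circle if $n$ is odd, and let $m:=n+\dim\Sigma$. Let $\Phi:M\times\Sigma\to S^m$ be smooth and of non-zero degree, and write $\Phi_t:=\Phi(\cdot,t)$. Let $\mathbb S=\mathbb S^+\oplus\mathbb S^-$ be the spinor bundle of $S^m$, and put $W_t:=\mathbb S_M\otimes\Phi_t^*\mathbb S$.

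Tangent vectors $v$ of $M$ act on $W_t$ by skew-adjoint maps $c(v)$, given by Clifford multiplication tensored with the grading of $\mathbb S$. Vectors $X\in\Phi_t^*TS^m$ act by self-adjoint maps $\bar c(X)$, given by $i$ times Clifford multiplication on $\mathbb S$. The two actions anticommute, and $\bar c(X)^2=|X|^2$. We identify the spinor bundles of $g$ and $h$ using $(h^{-1}g)^{1/2}$. The two spin connections then differ by a term linear in $\gradh g$, so the connection is also defined for $L^\infty\cap W^{1,2}$-metrics.

For a smooth metric let $D_t:=\sum c(e_i)\nabla_i$. If $n$ is even, its index with respect to the total grading is
\[
\pm\int_{M\times\Sigma}\hat A(M)\,\Phi^*\mathrm{ch}(\mathbb S^+-\mathbb S^-)=\pm2\deg\Phi\neq0 .
\]
If $n$ is odd, the same number is the spectral flow of the loop $(D_t)$, by Atiyah--Patodi--Singer~\cite[Section~7]{APS}. Neither changes under relatively compact perturbations of the appropriate symmetry. Let $X$ be a bounded section of $\Phi^*TS^m$ which is continuous outside a finite set. Then $\bar c(X_t):W^{1,2}\to L^2$ is compact and norm continuous in $t$. Therefore
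\begin{equation}\label{kernel}
\ker\big(D_t+\bar c(X_t)\big)\neq0\quad\text{for some }t\in\Sigma .
\end{equation}
In the following, $|\cdot|_{\tr}$ denotes the sum of the singular values.

\begin{thm}\label{spinor}
Let $M$ and $\Phi$ be as above, and let $X$ be a smooth section of $\Phi^*TS^m$. Let $g\in W^{1,2+\si}(M)$, $\si=1-\frac2n$, be an $L^\infty$-metric with $\Sc_g\geq b$ in the distributional sense.

Then there are $t\in\Sigma$ and a non-zero section $\chi\in L^2\cap W^{1,1}$ of $W_t$ such that
\begin{equation}\label{spinorest}
\int_M\Big(|\nabla\chi|^2+\big(\tfrac b4+|X_t|^2\big)|\chi|^2\Big)dg\le\int_M\big(|\nabla X_t|_{\tr}+C(n)|d\Phi_t|^2\big)|\chi|^2dg ,
\end{equation}
where norms and connections refer to $g$.
\end{thm}

\begin{proof}
Let $g_j,\la_j,e_j$ be given by Lemma~\ref{truncate} with $p=2+\si$. In Steps 1--3 all quantities refer to $g_j$, and we omit the index $j$. The positive constants $c,C$ are independent of $j$, and $o(1)$ refers to $j\to\infty$.

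Fix $s>\frac n2$ with $2s-\si<n$, and let $q:=\frac{2s}{s-1}\in(2,\frac{2n}{n-2})$. Fix $r<2$ so close to $2$ that $W^{1,r}\subset L^q$ and $\frac1r+\frac1q<1$. Then fix $\theta\in(0,\frac12]$ so small that
\[
\frac{\theta r}{2-r}\le1,\qquad a:=s+\frac{s-\si}{1-\theta}<n .
\]

\emph{Step 1: the weight.} Let $P=P_j\to\infty$ so slowly that $P^3\la^{2+\si}\int e\to0$. Put $U_0:=P\la^\si$ and $\mu:=PU_0\la^2e$, and solve
\[
-\Delta U+P^{-1}U=\mu .
\]
Then $U$ is positive and lies in $W^{2,l}$ for all $l<\infty$. Integrating the equation against $1$ and against $U^{-1}$ gives
\begin{equation}\label{small}
\int U=o(1),\qquad\int|\nabla\log U|^2=o(1).
\end{equation}
We define
\begin{gather*}
w:=\Psi(U):=U+U^{1-\theta}+U_0\log(1+U/U_0),\qquad H:=w^{1/\si},\qquad Y:=-\nabla\log H,\\
\de:=\max\big\{(1+U)^{-\theta},\ \min\{U/U_0,\,U_0/U\}\big\}\le1 .
\end{gather*}
We have $U\le w\le2U+U^{1-\theta}$, so $\int w=o(1)$. Moreover $\frac12\le U\Psi'/\Psi\le1$, and
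\[
-\frac{U^2\Psi''}{\Psi}\geq\frac{\theta(1-\theta)U^{-\theta}+UU_0(U+U_0)^{-2}}{2+U^{-\theta}}\geq c\de .
\]
Hence $\si|Y|\le|\nabla\log U|$, and
\begin{equation}\label{super}
-\frac{\Delta w}w\geq\frac\mu{2U}-\frac1P+c\de|Y|^2 .
\end{equation}
Since $\de^{-r/(2-r)}\le1+U$, H\"older's inequality gives, for all $f$,
\begin{equation}\label{holder}
\|f\|_{L^r}^2\le C\int\de f^2 .
\end{equation}

For $y\in S^m$ let $d_y(x):=\dist(\{\pm y\},\Phi(\{x\}\times\Sigma))$. The set $\Phi(\{x\}\times\Sigma)$ is a point in $S^n$ or a curve of bounded length in $S^{n+1}$. As $a<n$, we have $\int_{S^m}d_y(x)^{-a}dy\le C$ for all $x$. By the theorems of Fubini and Sard we can choose $y=y_j$ such that $\pm y$ are regular values of $\Phi$ and $d:=d_y$ satisfies
\begin{equation}\label{goody}
\int wd^{-a}=o(1).
\end{equation}
Let $\nu$ be the pull-back under $\Phi$ of the unit vector field $\nabla\dist(\cdot,y)$. It is smooth outside a finite set, and $|\nabla\nu_t|\le C/d\in L^a(M)\subset L^{n/2}(M)$.

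\emph{Step 2: the weighted Lichnerowicz formula.} Let $\beta:=\frac1{2(n-1)}$, $\al:=(n-2)\beta$ and $\mathcal A:=\bar c(\al H\nu+X)$. By \eqref{kernel}, $D_t+\mathcal A_t$ has a non-trivial kernel for some $t=t_j$, which we also omit from the notation. Multiplying an element of the kernel by $H^{-\beta}$, we obtain $\chi\in W^{1,2}$ with
\begin{equation}\label{dirac}
D\chi=\beta c(Y)\chi-\mathcal A\chi,\qquad\int\phi^2=1,\quad\text{where }\phi:=|\chi| .
\end{equation}
Put $\nabla'\chi:=\nabla\chi+\frac12Y\otimes\chi$. Its Clifford contraction is $D'\chi=n\beta c(Y)\chi-\mathcal A\chi$. Let
\[
Q:=|\nabla'\chi|^2-\tfrac1n|D'\chi|^2\geq0
\]
be the squared norm of the projection of $\nabla'\chi$ onto the kernel of Clifford contraction. The mixed terms cancel in
\[
|D\chi|^2-\tfrac1n|D'\chi|^2=-\tfrac1{4(n-1)}|Y|^2\phi^2+\tfrac{n-1}n|\mathcal A\chi|^2 .
\]
Integration by parts gives $\int|\nabla'\chi|^2=\int\big(|\nabla\chi|^2+(\frac14|Y|^2-\frac12\dv Y)\phi^2\big)$. We combine these identities with the Lichnerowicz formula $D^2=\nabla^*\nabla+\frac14\Sc+\mathcal R$, in which $|\mathcal R|\le C(n)|d\Phi|^2$, and get
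\begin{multline}\label{lich}
\int\Big(4Q+\big(\Sc+2\dv Y-\tfrac{n-2}{n-1}|Y|^2\big)\phi^2\Big)\\
\le\int\Big(\tfrac{4(n-1)}n|\mathcal A\chi|^2+C(n)|d\Phi|^2\phi^2\Big)\le\kappa\int H^2\phi^2+\mathcal B+C\mathcal F .
\end{multline}
Here
\[
\kappa:=\frac{(n-2)^2}{n(n-1)},\qquad\mathcal B:=\int\Big(\tfrac{4(n-1)}n|X|^2+C(n)|d\Phi|^2\Big)\phi^2,\qquad\mathcal F:=\int\frac Hd\,\phi^2 .
\]

For any section $V\in L^\infty\cap W^{1,n/2}$ of $\Phi_t^*TS^m$, the anticommutation of $c$ and $\bar c$ yields
\begin{equation}\label{anti}
2\operatorname{Re}\int\langle D\chi,\bar c(V)\chi\rangle=\int\sum_i\langle c(e_i)\bar c(\nabla_iV)\chi,\chi\rangle .
\end{equation}
We take $V=H\nu$, for which $\nabla V=-HY\otimes\nu+H\nabla\nu$, and insert \eqref{dirac}. This gives
\[
2\al\int H^2\phi^2\le(1-2\beta)\int H\langle c(Y)\bar c(\nu)\chi,\chi\rangle+C\mathcal F .
\]
Since $1-2\beta=2\al$, we get $\int H^2\phi^2\le\int H|Y|\phi^2+C\mathcal F$, or equivalently
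\[
\int H^2\phi^2\le\int\big(|Y|^2-(|Y|-H)^2\big)\phi^2+2C\mathcal F .
\]
We insert this in \eqref{lich}. The value of $\si$ enters through the identities
\[
\frac{n-2}{n-1}+\kappa=2\si,\qquad2\dv Y-2\si|Y|^2=-\frac2\si\frac{\Delta w}w .
\]
Using \eqref{super} and $\de|Y|^2+(|Y|-H)^2\geq c\de(|Y|^2+H^2)$, we arrive at
\begin{equation}\label{mainineq}
\int\big(4Q+\Sc\phi^2\big)+c\,\mathcal G\le\mathcal B+C\mathcal F+o(1),\qquad\mathcal G:=\int\Big(\de|Y|^2+\de H^2+\frac\mu U\Big)\phi^2 .
\end{equation}

\emph{Step 3: the error terms.} Let $\mathcal E:=1+\mathcal G+\int Q$. We have $|\nabla\phi|^2\le|\nabla\chi|^2\le CQ+C(1+|Y|^2+H^2)\phi^2$. So \eqref{holder} and the Sobolev inequality give
\begin{equation}\label{bounds}
\int\de|\nabla\chi|^2+\|\nabla\chi\|_{L^r}^2+\|(|Y|+H)\phi\|_{L^r}^2+\|\phi\|^2_{L^q}\le C\mathcal E .
\end{equation}

Where $U\le U_0$, we have $\de\geq U/U_0$, and hence $e\la^2/\de\le\mu/(PU)$. Where $U>U_0$, we have $\de H\geq U_0U^{1/\si-1}\geq U_0^{1/\si}\geq P\la$, and hence $e\la^2/\de\le CP^{-2}\de H^2$. Thus $\int e\la^2\de^{-1}\phi^2\le C\mathcal G/P$. By \eqref{almost} and the Cauchy--Schwarz inequality,
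\[
\int\Sc\phi^2\geq b-\int e\big(2\la\phi|\nabla\phi|+\la^2\phi^2\big)\geq b-CP^{-1/2}\mathcal E .
\]

To estimate $\mathcal F$, fix $\eta>0$. Where $\eta\de H\geq1/d$, we have $H/d\le\eta\de H^2$. Elsewhere $H\le C_\eta d^{-1/(1-\theta)}$, because $\de\geq(2H)^{-\theta}$ whenever $H\geq1$. On this second set $(H/d)^s=wH^{s-\si}d^{-s}\le C_\eta wd^{-a}$. Therefore
\[
\mathcal F\le\eta\,\mathcal G+C_\eta\Big(\int wd^{-a}\Big)^{1/s}\|\phi\|_{L^q}^2 .
\]
As $\eta$ is arbitrary, \eqref{goody} and \eqref{bounds} show that $\mathcal F=o(1)\mathcal E$. Since $\mathcal B\le C$, we conclude from \eqref{mainineq} that
\begin{equation}\label{final}
\mathcal E\le C,\qquad4\int Q+b\le\mathcal B+o(1).
\end{equation}

\emph{Step 4: the limit.} After passing to a subsequence, $t_j\to t$ and $g_j\to g$ almost everywhere. We identify $W_{t_j}$ with $W_t$ by parallel transport. The connection coefficients converge in $L^2$. By \eqref{bounds}, the sections $\chi_j$ are therefore bounded in $L^q$ and in $W^{1,r_1}$ for some $r_1>1$. So we may assume that $\chi_j\to\chi$ strongly in $L^{r/(r-1)}\subset L^2$, and that $\nabla^{g_j}\chi_j\rightharpoonup\nabla^g\chi$ weakly in $L^r$. In particular $\int|\chi|^2dg=1$.

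The functions $(|Y_j|+H_j)\phi_j$ are bounded in $L^r$, and tend to zero in measure by \eqref{small}. Hence they tend to zero in $L^1$, and \eqref{dirac} gives $D\chi=-\bar c(X)\chi$. By weak lower semicontinuity,
\[
\liminf_{j\to\infty}\int Q_j\,dg_j\geq\int\big(|\nabla\chi|^2-\tfrac1n|X|^2|\chi|^2\big)dg .
\]
Thus \eqref{final} implies
\[
\int\big(|\nabla\chi|^2+\tfrac b4|\chi|^2\big)dg\le\int\big(|X|^2+C(n)|d\Phi|^2\big)|\chi|^2dg .
\]
Finally, \eqref{anti} with $V=X$ passes to the limit and gives $2\int|X|^2|\chi|^2dg\le\int|\nabla X|_{\tr}|\chi|^2dg$. The sum of the last two inequalities is \eqref{spinorest}.
\end{proof}

For the rigidity statements we need the following theorem of Heinonen--Kilpel\"ainen~\cite{HK}.

\begin{thm}\label{HK}
Let $F$ be a Lipschitz map from an open subset of $\R^n$ to $\R^n$, with $F\in W^{2,2}_{\loc}$ and $\det dF\geq c>0$ almost everywhere. Then $F$ is a local homeomorphism, and hence locally bi-Lipschitz.
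\end{thm}

\begin{proof}[Proof of Theorem~\ref{main3}]
We write $g=g_0$. Enlargeability provides finite spin covers $M_i$ and maps $\Phi^i:M_i\times\Sigma\to S^m$ of non-zero degree with $\sup|d\Phi^i_t|\to0$. (For odd $n$, compose with a fixed map $S^n\times S^1\to S^{n+1}$ of degree one.) Theorem~\ref{spinor} with $X=0$ gives sections $\chi_i\neq0$ with
\begin{equation}\label{almostparallel}
\int_{M_i}\big(|\nabla\chi_i|^2+\tfrac b4|\chi_i|^2\big)dg\le o(1)\int_{M_i}|\chi_i|^2dg .
\end{equation}
Hence $b=0$.

\emph{The case $M=\T^n=\R^n/\mathbb Z^n$.} Define a flat metric $g_\infty$ by its norm on constant covectors:
\[
|\xi|^2_{g_\infty}:=\min_{f\in W^{1,2}(\T^n)}\fint_{\T^n}|\xi+df|_g^2\,dg .
\]
Consider maps $F:(\T^n,g)\to(\T^n,g_\infty)$ of the form $F(x)=x+f(x)$, with $f\in W^{1,2}(\T^n,\R^n)$. We claim that
\begin{equation}\label{trace}
n_F:=\fint_{\T^n}|dF|_{\tr}\,dg\geq n .
\end{equation}

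Suppose not. By density, $n_F<n$ for some smooth $F$. Fix $\Phi:\T^n\times\Sigma\to S^m$ of non-zero degree, and a section $X$ of $\Phi^*TS^m$ transverse to the zero section. After a deformation near each zero $(x_0,t_0)$, we may assume that $X=(x-x_0,t-t_0)$ there, with respect to $g_\infty$-Euclidean coordinates and an orthonormal frame. (The last entry is absent if $n$ is even.)

The metrics with coefficients $g^{(k)}(x):=g(kx)$, $k\in\N$, have non-negative distributional scalar curvature. The maps $F_k(x):=x+\frac1kf(kx)$ converge uniformly to the identity. For fixed $s>0$ we apply Theorem~\ref{spinor} to $g^{(k)}$, $\Phi(F_k(x),t)$ and $sX(F_k(x),t)$, and normalise the resulting sections in $L^2$. Their lengths $\phi_k$ are bounded in $W^{1,2}$. So a subsequence converges to some $\phi\neq0$, weakly in $W^{1,2}$ and strongly in $L^2$, and $t_k\to t$. The lower bound in periodic homogenisation \cite[Chapter~24]{DM} states that
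\[
\liminf_{k\to\infty}\int|\nabla\phi_k|^2_{g^{(k)}}dg^{(k)}\geq\vol(\T^n,g)\int|\nabla\phi|^2_{g_\infty}dx .
\]
In the other terms of \eqref{spinorest}, the bounded oscillating coefficients converge weakly to their averages. We obtain
\begin{equation}\label{oscillator}
\int\big(|\nabla\phi|_{g_\infty}^2+s^2|X_t|^2\phi^2\big)dx\le\int(sB_t+C)\phi^2dx ,
\end{equation}
where $C$ is independent of $s$, and $B_t(x):=\fint|\nabla X_t(x)\circ dF(z)|_{\tr}\,dg(z)$. The function $B$ is continuous on $\T^n\times\Sigma$ and equals $n_F$ at the zeros of $X$.

Cutting off the fields $x-x_0$ gives a smooth family of vector fields $V_t$ on $\T^n$ with $|V|_{g_\infty}\le|X|$, and with $\dv V=n$ at the zeros of $X$. Fix $\vartheta\in(n_F/n,1)$. Combining \eqref{oscillator} with $\int|\nabla\phi+\vartheta s\phi V_t|^2_{g_\infty}dx\geq0$, we get
\[
\int\Big((1-\vartheta^2)s^2|X_t|^2+s(\vartheta\dv V_t-B_t)-C\Big)\phi^2dx\le0 .
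\]
For large $s$ the bracket is positive on all of $\T^n\times\Sigma$. This contradiction proves \eqref{trace}.

Now let $F$ be the map whose components are the minimisers in the definition of $g_\infty$. Then $\fint|dF|^2dg=n$. By \eqref{trace}, the singular values $s_i$ of $dF$ satisfy
\[
\fint\sum_i(s_i-1)^2dg=2n-2n_F\le0 .
\]
So $g=F^*g_\infty$, and $F$ is Lipschitz. Its components solve $\partial_i(\sqrt{\det g}\,g^{il}\partial_lF)=0$. As the coefficients are in $W^{1,2}$ and $dF$ is bounded, difference quotients give $F\in W^{2,2}$. The sign of $\det dF$ is then a $W^{1,2}$-function, hence constant, and it is positive because $F$ has degree one. By Theorem~\ref{HK}, $F$ is a covering of degree one, and thus a bi-Lipschitz homeomorphism.

\emph{The case $n=3$.} The bundle $\mathbb S$ is trivial, and in a fixed unitary trivialisation the connection forms of $(\Phi_t^i)^*\mathbb S$ tend to zero uniformly. Taking a component of $\chi_i$, we see that \eqref{almostparallel} holds for untwisted spinors. We lift them to the universal cover $\tilde M$.

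Let $\Gamma$ be the group of orientation preserving deck transformations, which acts on spinors up to sign. Let $\Omega\subset\tilde M$ be a smooth, bounded, connected domain containing a fundamental domain of $\Gamma$. The translates of $\Omega$ by representatives of $\pi_1(M_i)\backslash\Gamma$ cover $M_i$ with multiplicity between $1$ and $C(\Omega)$. Choosing suitable translates, we find spinors $\psi_i$ on $\Omega$ with $\|\psi_i\|_{L^2}=1$ and $\|\nabla\psi_i\|_{L^2}\to0$. Their lengths are bounded in $W^{1,2}\subset L^6$. So the $\psi_i$ are bounded in $W^{1,3/2}$, and subconverge in $L^2$ to a non-zero parallel spinor, which has constant length. Exhausting $\tilde M$ by such domains gives a parallel spinor of unit length on $\tilde M$.

Since $\mathrm{Spin}(3)$ acts simply transitively on unit spinors, we obtain a parallel, oriented, $g$-orthonormal coframe of class $L^\infty\cap W^{1,2}_{\loc}$. Parallel one-forms are closed. So the coframe equals $dF$ for a Lipschitz map $F:\tilde M\to\R^3$ in $W^{2,2}_{\loc}$, with $F^*g_E=g$. By Theorem~\ref{HK} and the completeness of $\tilde M$, the map $F$ is a covering, and hence a bi-Lipschitz homeomorphism. Each deck transformation changes the parallel coframe by a constant orthogonal matrix, so it acts on $\R^3$ by an isometry. Thus $F$ descends to a bi-Lipschitz homeomorphism from $M$ onto a closed flat manifold. The latter is diffeomorphic to $M$, since smooth structures are unique in dimension three.
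\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} E.~Acerbi and N.~Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. 86 (1984).

\bibitem{APS} M.~F.~Atiyah, V.~K.~Patodi, and I.~M.~Singer, \emph{Spectral asymmetry and Riemannian geometry. III}, Math. Proc. Cambridge Philos. Soc. 79 (1976).

\bibitem{Bam} R.~H.~Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).

\bibitem{BZ} Y.~Bi and J.~Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

\bibitem{BJ} H.~L.~Bray and J.~L.~Jauregui, \emph{A geometric theory of zero area singularities in general relativity}, Asian J. Math. 17 (2013).

\bibitem{BG} P.~Burkhardt-Guim, \emph{Smoothing $L^\infty$ Riemannian metrics with nonnegative scalar curvature outside of a singular set}, arXiv:2406.04564.

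\bibitem{CFZ} S.~Cecchini, G.~Frenck, and R.~Zeidler, \emph{Positive scalar curvature with point singularities}, preprint (2024).

\bibitem{CZ} S.~Cecchini and R.~Zeidler, \emph{Scalar and mean curvature comparison via the Dirac operator}, Geom. Topol. 28 (2024).

\bibitem{DM} G.~Dal Maso, \emph{An introduction to $\Gamma$-convergence}, Birkh\"auser, 1993.

\bibitem{DSS} A.~Deruelle, F.~Schulze, and M.~Simon, \emph{On the regularity of Ricci flows coming out of metric spaces}, J. Eur. Math. Soc. 24 (2022).

\bibitem{GL} M.~Gromov and H.~B.~Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group. I}, Ann. of Math. 111 (1980).

\bibitem{Haf} E.~Hafemann, \emph{A low-regularity Riemannian positive mass theorem for non-spin manifolds with distributional curvature}, arXiv:2602.03451.

\bibitem{HK} J.~Heinonen and T.~Kilpel\"ainen, \emph{BLD-mappings in $W^{2,2}$ are locally invertible}, Math. Ann. 318 (2000).

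\bibitem{JSZ} W.~Jiang, W.~Sheng, and H.~Zhang, \emph{Weak scalar curvature lower bounds along Ricci flow}, Sci. China Math. 66 (2023).

\bibitem{KWW} M.~Khuri, J.~Wang, and J.~Wang, \emph{Riemannian positive mass theorem in all dimensions in the presence of low-codimension singularities}, arXiv:2606.23529.

\bibitem{KN} D.~Kotschick and C.~Neofytidis, \emph{On three-manifolds dominated by circle bundles}, Math. Z. 274 (2013).

\bibitem{Lan} N.~S.~Landkof, \emph{Foundations of modern potential theory}, Springer, 1972.

\bibitem{LL} D.~A.~Lee and P.~G.~LeFloch, \emph{The positive mass theorem for manifolds with distributional curvature}, Comm. Math. Phys. 339 (2015).

\bibitem{LLS} M.-C.~Lee, F.~Litzinger, and M.~Simon, \emph{Spaces with distributional scalar curvature bounded from below: Optimal regularity and positive mass}, arXiv:2606.23272.

\bibitem{LSW} Y.~Li, G.~Su, and X.~Wang, \emph{Spectral flow, Llarull's rigidity theorem in odd dimensions and its generalization}, Sci. China Math. 67 (2024).

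\bibitem{LS} F.~Litzinger and M.~Simon, \emph{Ricci--DeTurck flow of almost continuous $L^2$-metrics, and metrics with distributional scalar curvature bounded from below}, arXiv:2511.23234.

\bibitem{Loh} J.~Lohkamp, \emph{Scalar curvature and hammocks}, Math. Ann. 313 (1999).

\bibitem{Simon} M.~Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. 10 (2002).

\bibitem{WWX} J.~Wang, J.~Wang, and Z.~Xie, \emph{$L^\infty$-metrics on tori and Schoen's conjecture}, arXiv:2606.21325.

\end{thebibliography}

\end{document}
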